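# Ramanujan-type congruences with cube-free modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell$ be an odd prime, and let $f$ be a modular form of half-integral weight and level prime to $\ell$. We prove that $f$ has no congruence modulo $\ell$ on a progression whose modulus is cube-free and prime to $\ell$ and the level, unless its reduction is supported on finitely many square classes. It follows that Ramanujan's three congruences account for all congruences $p(An+B)\equiv0 \pmod \ell$ with $A$ cube-free, which answers a question of Ahlgren, Beckwith and Raum. It also follows that for $\ell\ge5$ there are infinitely many imaginary quadratic fields with class number prime to $\ell$ and any prescribed splitting at finitely many primes. This removes all the restrictions in a theorem of Wiles. The proof combines a trace relation for products with theta series with the Taylor–Wiles method.

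## 1. Introduction

A series $\sum a(n)q^n$ has a *Ramanujan-type congruence* modulo $\ell$ if $a(An+B)\equiv0 \pmod \ell$ for all $n$. The case $A=\ell$ is governed by theta cycles. This is the method of Kiming–Olsson [KO] and Ahlgren–Boylan [AB] for the partition function, and of Dewar–Richter [DR] for Jacobi and Siegel forms. When $A$ may be divisible by cubes, Hecke operators produce many congruences in half-integral weight [At, On, AAT]. We settle the intermediate case of cube-free moduli.

Fix an odd prime $\ell$ and a place $\lambda\mid\ell$ of $\overline{\mathbb Q}\subset\mathbb C$. Say that $\sum a(n)q^n$ is of *theta type* if the $n>0$ with $a(n)\not\equiv0\pmod\lambda$ lie in finitely many square classes.

**Theorem A.** *Let $f=\sum a(n)q^n$ be a holomorphic modular form of weight $k\in\frac12+\mathbb Z$ on $\Gamma_1(N)$, where $4\mid N$ and $\ell\nmid N$, with $\lambda$-integral algebraic coefficients. Suppose that $f$ is not of theta type. Then for every cube-free $A$ prime to $N\ell$ and every $B$, the integers $n\equiv B\pmod A$ with $a(n)\not\equiv0\pmod\lambda$ meet infinitely many square classes.*

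The hypothesis is necessary, since a form of theta type vanishes on the non-residues modulo suitable primes. We do not assume that $f$ is a cusp form or an eigenform, and there is no condition on $\ell$ or $A$ beyond those stated.

**Theorem B.** *Let $\ell$ be any prime, let $0\le B<A$, and suppose that $A$ is not divisible by the cube of any prime $\ge5$. If $p(An+B)\equiv0\pmod\ell$ for all $n\ge0$, then $\ell\in\{5,7,11\}$, $\ell\mid A$ and $24B\equiv1\pmod\ell$.*

Thus the progression lies inside $5n+4$, $7n+5$ or $11n+6$. Atkin's congruence $p(13\cdot11^3n+237)\equiv0\pmod{13}$ shows that cubes must be excluded.

**Theorem C.** *Let $\ell\ge5$ be prime, and let $S_+,S_-,S_0$ be any disjoint finite sets of primes. There are infinitely many imaginary quadratic fields with class number prime to $\ell$ in which the primes of $S_+$ split, those of $S_-$ are inert, and those of $S_0$ ramify.*

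In the setting of [DR] we obtain the following.

**Corollary D.** *Let $\ell\ge5$, and let $F=\sum a(T)e^{\pi i\,\mathrm{tr}(TZ)}$ be a Siegel modular form of degree $2$ and level $1$ with $\ell$-integral rational coefficients. Suppose that $a(T_0)\not\equiv0\pmod\ell$ for a primitive $T_0>0$, and that some prime $v\nmid2\ell$ divides $\det T_0$ to odd order. Then for every cube-free $A$ prime to $2\ell$ and every $B$, there is a $T$ with*
$$a(T)\not\equiv0 \pmod \ell,\qquad \det T\equiv B\pmod A,\qquad \left(\tfrac{\det T}{\ell}\right)=\left(\tfrac{\det T_0}{\ell}\right).$$

### Previous results

*Half-integral weight.* Bruinier [Br] and Ono–Skinner [OS] proved non-vanishing theorems modulo $\ell$ with local conditions. These exclude finitely many $\ell$, depending on the form and the conditions, or they restrict Hecke eigenvalues. Raum [Rau] showed that Ramanujan-type congruences come either from Hecke eigenvalues or from congruences with cube-free modulus. Theorem A shows that, away from $N\ell$, the second kind occurs only for forms of theta type.

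*Partitions.* The case $A=\ell$ of Theorem B is due to [KO, AB]. Radu [R1, R2] proved that any congruence has $\ell\ge5$, $\ell\mid A$ and $\left(\frac{1-24B}{\ell}\right)\ne1$. Ahlgren, Beckwith and Raum [ABR] asked whether there are new congruences with $A=\ell Q$ or $A=\ell Q^2$, where $Q$ is prime. For $A=\ell Q$ and $17\le\ell<10^4$ they proved that the possible $Q$ have density zero. For general $\ell$ they proved this unless the relevant values of $p(n)$ are almost all divisible by $\ell$. To our knowledge the question was not settled for any single $\ell\ge5$.

*Class numbers.* Bruinier [Br] allowed local conditions at primes $\not\equiv0,\pm1\pmod\ell$. Wiles [Wi] treated odd primes under weaker congruence restrictions; for example, no split prime may be $\equiv-1\pmod\ell$. Beckwith, Raum and Richter [BRR] removed this restriction when only split odd primes are prescribed. Arbitrary conditions were available only for $\ell=3$, by counting cubic fields [BV].

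### The method

A congruence with cube-free modulus leads to a form $f$ supported on one square class at a prime $Q\nmid N\ell$. Locally at $Q$, such a form behaves like an even Weil representation, which is the metaplectic counterpart of a one-dimensional representation. Theorem A is therefore an analogue of Ihara's lemma.

Products of $f$ with suitable unary theta series have integral weight and are killed by $T_Q$, up to constants. If $f$ is not of theta type, a combination $g$ of such products has a component with large Galois image (§4). By varying the theta factor, we show that this component is, up to invertible Euler factors, a trace from Taylor–Wiles level of a form that is still killed by $T_Q$ (§6). But the equation $T_Q=0$ lowers the dimension of the deformation space by one, and this forces such traces to vanish (§5).

Several ingredients have precedents. The analysis at $Q$ is close to [Br, ABR, Rau]. Multiplication by a theta series is used in [OS, BGS]. The auxiliary prime in §4 is a good-dihedral prime in the sense of Khare–Wintenberger [KW]. Varying the theta factor is a tame version of the usual construction of $\Lambda$-adic forms as products. Manning and Shotton [MS] used patching, in a different way, to prove Ihara's lemma for Shimura curves.

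## 2. Modular forms modulo $\ell$

Let $\mathbb F=\overline{\mathbb F}_\ell$ be the residue field of $\lambda$. Put $\theta=\sum_{y\in\mathbb Z}q^{y^2}$ and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. A *level* is a positive multiple of $4$ that is prime to $\ell$. For $k\in\frac12\mathbb Z$, the group $\Gamma_0(4)$ acts in weight $k$ by
$$f|\gamma=\big(\theta(\gamma\tau)/\theta(\tau)\big)^{-2k}f(\gamma\tau).$$
This action respects products. On $\Gamma_1(4)$ we have $\theta(\gamma\tau)/\theta(\tau)=\left(\frac cd\right)(c\tau+d)^{1/2}$.

Let $\mathcal M_k$ be the space of reductions of $\lambda$-integral $q$-expansions of holomorphic forms of weight $k$ on $\Gamma(M)$, for all levels $M$. By the $q$-expansion principle, applied to $f\theta$ when $k\notin\mathbb Z$, the action of $\Gamma_0(4)$ descends to $\mathcal M_k$. So do the substitutions $\tau\mapsto m\tau,\ \tau/m,\ \tau+1/m$ for $\ell\nmid m$. Hence the usual coset computations are valid in $\mathcal M_k$.

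Write $\mathcal M_k(\Gamma)$ for the $\Gamma$-invariants, and put $\mathcal M_k(N)=\mathcal M_k(\Gamma_1(N))$. Since $E_{2\ell-2}\equiv1$, we may always raise the weight. For $f=\sum a(n)q^n$, call $n$ an *exponent* of $f$ if $a(n)\ne0$, and set
$$f|U_m=\sum a(mn)q^n,\qquad f|V_m=f(m\tau),\qquad f_{[B,A]}=\sum_{n\equiv B\ (A)}a(n)q^n .$$

We use two transformation formulas. For $\left(\begin{smallmatrix}a&mb\\c&d\end{smallmatrix}\right)\in\Gamma_1(4)$,
$$f(\tau/m)\Big|\begin{pmatrix}a&mb\\c&d\end{pmatrix}=\left(\frac md\right)^{2k}\left(f\Big|\begin{pmatrix}a&b\\mc&d\end{pmatrix}\right)(\tau/m).\tag{2.1}$$
For a prime $v\nmid N\ell$, choose $w=\left(\begin{smallmatrix}va&b\\c&d\end{smallmatrix}\right)\in\Gamma_1(N)$ and put $\sigma=\left(\begin{smallmatrix}a&b\\c&vd\end{smallmatrix}\right)\in\Gamma_0(N)$. Then, with a constant $c_v\in\mathbb F^\times$,
$$f(\tau/v)|w=c_v\,(f|\sigma)|V_v.\tag{2.2}$$
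The map $f\mapsto f|\sigma$ is an automorphism of $\mathcal M_k(N)$, and it is the identity if $v\equiv1\pmod N$.

We also use standard facts in integral weight $\kappa\ge2$ (see [Gr]). Suppose $\Gamma(M)\subset\Gamma\subset\Gamma_1(N)$ for levels $M,N$ with $N>4$. Then $\mathcal M_\kappa(\Gamma)$ is the space of Katz forms, and its elements lift to characteristic zero on $\Gamma$. If also $\Gamma_1(M)\subset\Gamma\subset\Gamma_0(M)$, it is the direct sum of generalized eigenspaces $\mathcal M_\kappa(\Gamma)_{\mathfrak m}$ for the operators $T_v,\langle v\rangle$ with $v\nmid M\ell$. Each system of eigenvalues $\mathfrak m$ corresponds to an odd semisimple representation $\bar\rho_{\mathfrak m}:G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb F)$. Traces between such groups commute with these operators and with the projections $g\mapsto g_{\mathfrak m}$. A form with constant $q$-expansion is a multiple of a power of the Hasse invariant, so its $\mathfrak m$-component vanishes when $\bar\rho_{\mathfrak m}$ is irreducible.

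**Lemma 2.1** (cf. [R1, Rau]). *Let $f\in\mathcal M_k(N)$ and $\ell\nmid A$. Then $f_{[B,A]}\in\mathcal M_k(NA^2)$. If $(A,N)=1$ and $f_{[B,A]}=0$, then $f_{[a^2B,A]}=0$ for all $a$ prime to $A$.*

*Proof.* We have $f_{[B,A]}=A^{-1}\sum_{j\bmod A}e^{-2\pi iBj/A}f(\tau+j/A)$. Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_1(N)$ with $NA^2\mid c$. Then
$$\begin{pmatrix}1&j/A\\0&1\end{pmatrix}\gamma\begin{pmatrix}1&-d^2j/A\\0&1\end{pmatrix}$$
lies in $\Gamma_1(N)$. It has lower left entry $c$ and lower right entry $\equiv d\pmod{c/A}$, so it has the same multiplier as $\gamma$. Hence $f_{[B,A]}|\gamma=f_{[a^2B,A]}$, which gives both claims. ∎

**Lemma 2.2.** *If a prime $v\nmid N\ell$ divides every exponent of $f\in\mathcal M_k(N)$, then $f$ is constant.*

*Proof.* Replacing $f$ by $f^2$, assume $k\in\mathbb Z$. The form $h=f(\tau/v)$ is fixed by $T$ and by $\Gamma_1(N)\cap\Gamma^0(v)$, which together generate $\Gamma_1(N)$. So $h\in\mathcal M_k(N)$, and $h=h|w$ is again a series in $q^v$ by (2.2). Now iterate. ∎

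**Lemma 2.3.** *Let $f\in\mathcal M_k(N)$.*

*(a) The form $f$ is of theta type if and only if every positive exponent has even order at every prime $v\nmid N\ell$.*

*(b) Suppose $f$ is not of theta type, and let $M$ be a positive multiple of $N$. There are an exponent $n_1$ and a prime $s\equiv1\pmod{8M\ell}$ with $\left(\frac{n_1}s\right)=-1$ such that $f_{[n_1,s]}$ is not of theta type. Moreover $h_{[n_1,s]}=0$ for every form $h$ of theta type whose level divides $M$.*

*Proof.* (a) One direction is clear. For the other, suppose the squarefree parts of the positive exponents are $d_1,\dots,d_t$, and some exponent $n_1$ has odd order at $v\nmid N\ell$. Choose a prime $s\nmid N\ell n_1$ such that $v$ is a non-residue modulo $s$ and all other prime factors of the $d_i$ are residues. Then $f_{[n_1,s]}$ is non-constant and $v$ divides all its exponents. This contradicts Lemma 2.2.

(b) Choose an exponent $n_1$ of odd order at a prime $v\nmid M\ell$. Choose a prime $s$ that is a non-residue modulo $v$, and is $1$ modulo $8M\ell$ and modulo the other prime factors of $n_1$. The claims follow from quadratic reciprocity and (a). ∎

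For a prime $p\equiv1\pmod{N\ell}$ and $h=\sum b(n)q^n\in\mathcal M_k(N)$, let $S_ph$ be the trace of $h|V_{p^2}$ from $\Gamma_1(N)\cap\Gamma_0(p^2)$ to $\Gamma_1(N)$. Up to an integral power of $p$, this is the Hecke operator of the double coset of $\mathrm{diag}(1,p^2)$. Since $p=1$ in $\mathbb F$,
$$S_ph=\begin{cases}(T_p^2-2)h,&k\in\mathbb Z,\\[2pt] \sum_n\big(b(p^2n)+\left(\tfrac np\right)b(n)+b(n/p^2)\big)q^n,&k\notin\mathbb Z.\end{cases}\tag{2.3}$$
The second line is [Sh, Theorem 1.7].

**Lemma 2.4.** *Let $k\ge5/2$ be half-integral and $f\in\mathcal M_k(N)$. There is a finite Galois extension $L/\mathbb Q$ containing $\zeta_{N\ell}$ such that $S_pf=2f$ for every prime $p$ that splits completely in $L$.*

*Proof.* Lift $f$ to $\Gamma(M)$ for a level $M$ divisible by $N$, and average over $T$. This gives a lift $\tilde f$ on $\Gamma_1(M)$. The operators $T(p^2)$ with $p\equiv1\pmod M$ are simultaneously diagonalizable on $M_k(\Gamma_1(M))$. On cusp forms, each system of eigenvalues is that of an eigenform of weight $2k-1$, by the Shimura correspondence [Sh]. On Eisenstein series the eigenvalue is $1+p^{2k-2}$, the factor by which $T(p^2)$ multiplies the constant term at every cusp.

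In both cases the eigenvalues are traces of Frobenius in a two-dimensional $\lambda$-adic representation of $G_{\mathbb Q}$. Choose $e$ such that $\ell^e\tilde f$ is a sum of $\lambda$-integral eigenforms. Take $L\ni\zeta_{M\ell}$ such that these finitely many representations are trivial modulo $\ell^{e+1}$ on $G_L$. ∎

## 3. Reduction to one square class

From now on $k\in\frac12+\mathbb Z$. Let $v\nmid N\ell$ be prime, and put
$$G=\Gamma_1(N)/(\Gamma_1(N)\cap\Gamma(v))=\mathrm{SL}_2(\mathbb F_v).$$
Let $I$ be the right $\mathbb F[G]$-module induced from the quadratic character of the lower triangular subgroup. It has a generator $e$ and a basis consisting of the $eT^j$ ($j \bmod v$) and $ew$. By (2.1), each $f\in\mathcal M_k(N)$ gives a $G$-map
$$\Phi_f:I\to\mathcal M_k(\Gamma_1(N)\cap\Gamma(v)),\qquad e\mapsto f(\tau/v).$$

Put $\zeta=e^{2\pi i/v}$. For $u\not\equiv0\pmod v$, the $\zeta^u$-eigenspace of $T$ in $I$ is a line, and its image is spanned by $f_{[u,v]}(\tau/v)$. The fixed space $I^T$ is spanned by $\sum_j eT^j$ and $ew$. Their images are $v\,f|U_v$ and $c_v(f|\sigma)|V_v$.

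We use two standard facts, valid because $\ell\nmid 2v$ (see [Bo]).

* **(G1)** We have $I=W_+\oplus W_-$ with $W_\pm$ irreducible. Here $W_\varepsilon$ is the space of even functions on $\mathbb F_v$ with the Weil representation of $ux^2$, for any $u$ with $\left(\frac uv\right)=\varepsilon$. In this model $T$ is multiplication by $\zeta^{ux^2}$.
* **(G2)** The permutation module $\mathbb F[\mathbb P^1(\mathbb F_v)]$ has exactly one non-trivial composition factor.

**Proposition 3.1.** *Let $Q\nmid N\ell$ be prime. Suppose $f\in\mathcal M_k(N)$ is not of theta type and $f_{[B,Q^2]}=0$ for some $B$. Then there are a sign $\varepsilon$ and a form in $\mathcal M_k(N)$, not of theta type, with the property*
$$\text{no exponent } n \text{ satisfies } \left(\tfrac nQ\right)=\varepsilon \text{ or } Q\,\|\,n.\tag{$*$}$$

*Proof.* Take $v=Q$. We first show that a nonzero $h\in\mathcal M_k(N)$ satisfies $(*)$ if $\Phi_h$ kills $W_\varepsilon$. Certainly $h_{[u,Q]}=0$ when $\left(\frac uQ\right)=\varepsilon$. Also $\Phi_h(I^T)$ is a line, spanned by $(h|\sigma)|V_Q$. Thus $h|U_Q$ is a series in $q^Q$, and $(*)$ holds.

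Suppose $Q\nmid B$. Lemma 2.1 gives $f_{[B,Q]}=0$. So $\Phi_f$ kills a nonzero vector of $W_\varepsilon$, where $\varepsilon=\left(\frac BQ\right)$. By (G1) it kills $W_\varepsilon$, and we are done.

Suppose $B=Qb$, and put $H=(f|U_Q)(\tau/Q)$. The form $f|U_Q$ transforms under the upper triangular subgroup of $G$ by the quadratic character. By (2.1), $H$ is therefore fixed by $\Gamma_1(N)\cap\Gamma^0(Q)$, so it generates a quotient of $\mathbb F[\mathbb P^1(\mathbb F_Q)]$. By hypothesis, the component of $H$ on which $T$ acts by $\zeta^b$ is zero. We claim that $G$ fixes $H$.

* If $Q\nmid b$, then $\zeta^b$ is not an eigenvalue of $T$ on this quotient. By (G2), all its composition factors are trivial. Since $T$ has order prime to $\ell$ in $G$, it fixes $H$. Hence so does $G$.
* If $Q\mid b$, then $Q$ of the $Q+1$ translates of $H$ sum to zero. By transitivity any $Q$ of them do, so all the translates are equal.

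Thus $f|U_Q=H|V_Q$ with $H\in\mathcal M_k(N)$. It follows that
$$\Phi_f(I^T)\subset\mathcal M_k(N)|V_Q=\{\Phi_h(ew):h\in\mathcal M_k(N)\}.$$
Let $\pi_\pm$ be the projections of $I$ onto $W_\pm$. Choose $f_\pm\in\mathcal M_k(N)$ with $\Phi_{f_\pm}(ew)=\Phi_f(\pi_\pm(ew))$. Since $ew$ generates $I$, we have $\Phi_{f_\pm}=\Phi_f\circ\pi_\pm$. So $f=f_++f_-$, and $\Phi_{f_\pm}$ kills $W_\mp$. At least one of $f_\pm$ is not of theta type. ∎

## 4. A component with large Galois image

Let $L/\mathbb Q$ be finite Galois. Call $\mathfrak m$ *large over $L$* if, after conjugation, there is a finite field $\mathbb F_0\subset\mathbb F$ with $|\mathbb F_0|>5$ and
$$\mathrm{SL}_2(\mathbb F_0)\subset\bar\rho_{\mathfrak m}(G_L)\subset\bar\rho_{\mathfrak m}(G_{\mathbb Q})\subset\mathbb F^\times\mathrm{GL}_2(\mathbb F_0).$$

**Proposition 4.1.** *Let $k\ge5/2$ and $\kappa=k+\frac12$. Let $f\in\mathcal M_k(N)$ be not of theta type, let $D\geq 1$ with $8D\mid N$, and let $L/\mathbb Q$ be finite Galois. There are arbitrarily large primes $s$ for which there is a finite sum*
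$$g=\sum_if_i\vartheta_i\in\mathcal M_\kappa(Ns^2)$$
*with the following properties.*

1. *Each $f_i$ is $f|V_{s^2}$ or some $f_{[u,s]}$.*
2. *Each $\vartheta_i$ equals $\sum_y\phi_i(y)q^{Dy^2}$ for a function $\phi_i:\mathbb Z/s\mathbb Z\to\mathbb F$.*
3. *We have $g_{\mathfrak m}\ne0$ for some $\mathfrak m$ that is large over $L$.*

*Proof.* Put $b=\max(5,[L:\mathbb Q])$. By Lemma 2.3(b), there are arbitrarily large primes $s\equiv1\pmod{8N\ell\, b!}$ such that some exponent of $f$ is a non-residue modulo $s$. Let $n_0$ be the least such exponent. Let $t$ be a prime factor of the odd number $(s+1)/2$. Then $t>b$ and $t\neq\ell$. Also $\ell\nmid s(s+1)$.

*Construction of $g$.* Apply §3 with $v=s$ to $f$ and to $\vartheta=\theta|V_D$. Realize $W_-$ and $W_+$ using the quadratic forms $n_0x^2$ and $y^2$. Then $W_-\otimes W_+$ consists of the functions $\varphi(x,y)$ on $\mathbb F_s^2$ that are even in each variable, inside the Weil representation of the anisotropic form $n_0x^2+y^2$. Multiplying the images under $\Phi_f$ and $\Phi_\vartheta$ gives a $G$-map
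$$\mu:W_-\otimes W_+\to\mathcal M_\kappa(\Gamma_1(N)\cap\Gamma(s)).$$

We claim that the coefficient of $q^{n_0/s}$ in $\mu(\varphi)$ is a fixed nonzero multiple of $\varphi(1,0)$. Let $1_x$ be the indicator function of $\{\pm x\}$. Since $\left(\frac Ds\right)=1$, the map $\Phi_\vartheta$ is injective on $W_+$. Since $\vartheta|U_s=\vartheta|V_s$, the form $\Phi_\vartheta(1_0)$ is a nonzero multiple of $\vartheta|V_s$. So $\Phi_\vartheta(1_y)$ has a nonzero constant term exactly when $y=0$.

The product $\Phi_f(1_0)\Phi_\vartheta(1_y)$ involves only $q^{n/s}$ with $n\equiv y^2\pmod s$, so it does not involve $q^{n_0/s}$. For $x\ne0$, the form $\Phi_f(1_x)$ involves only $q^{n/s}$ with $n\ge n_0$, and it involves $q^{n_0/s}$ exactly when $x=\pm1$. This proves the claim.

The rotation group $C$ of $n_0x^2+y^2$ is cyclic of order $s+1$. It acts freely on nonzero vectors and commutes with $G$. Let $\chi$ be a character of $C$ of order $t$. In characteristic zero, the $\chi$- and $\chi^{-1}$-eigenspaces of the Weil representation both afford the irreducible cuspidal representation $\pi_\chi$ of $G$, of dimension $s-1$. Its central idempotent $e_\chi$ is $\lambda$-integral, because $|G|/(s-1)=s(s+1)$.

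Define $\varphi(c\cdot(1,0))=\chi(c)+\chi(c)^{-1}$ for $c\in C$, and $\varphi=0$ off this orbit. Then $\varphi$ is even in each variable, it is fixed by $e_\chi$, and $\varphi(1,0)=2$. So $g_0=\mu(\varphi)$ is nonzero and fixed by $e_\chi$. Put $g=g_0(s\tau)$. Properties 1 and 2 follow from the description of $\Phi_f$ and $\Phi_\vartheta$ in §3.

*The Galois representation.* Lift $g_0$ to characteristic zero on $\Gamma_1(N)\cap\Gamma(s)$ and apply $e_\chi$. The idempotent $e_\chi$ is invariant under inversion and under conjugation by $\mathrm{GL}_2(\mathbb F_s)$. So it also fixes the corresponding adelic form, acting through $\mathrm{SL}_2(\mathbb Z_s)$. Every automorphic representation contributing to the lift is therefore unramified outside $Ns$, and at $s$ it is a depth-zero supercuspidal representation containing $\pi_\chi$.

Since $g\neq0$, one of these representations reduces to a system $\mathfrak m$ with $g_{\mathfrak m}\ne0$. By local-global compatibility [Ca], inertia at $s$ acts in its $\lambda$-adic representation by two characters. Their ratio has order $t$, and Frobenius interchanges them. As $t\ne\ell$, the same holds for $\bar\rho=\bar\rho_{\mathfrak m}$. So $\bar\rho|_{G_{\mathbb Q_s}}$ is irreducible, and the projective image of $\bar\rho$ has an element of prime order $t>5$.

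Suppose the projective image were dihedral. Its cyclic subgroup of index two would define a quadratic field unramified outside $N\ell s$. This field is also unramified at $s$, because $t$ is odd. Since $s\equiv1\pmod{8N\ell}$, the prime $s$ would split in it. This contradicts irreducibility at $s$.

By Dickson's classification, the projective image is thus $\mathrm{PSL}_2(\mathbb F_0)$ or $\mathrm{PGL}_2(\mathbb F_0)$. Here $|\mathbb F_0|>5$, because $t$ divides $|\mathbb F_0|^2-1$. The image of $G_L$ is a normal subgroup of index at most $b<t$. So it is non-trivial, and hence contains $\mathrm{PSL}_2(\mathbb F_0)$. Taking commutators gives $\mathrm{SL}_2(\mathbb F_0)\subset\bar\rho(G_L)$. ∎

## 5. Forms killed by $T_Q$ at Taylor–Wiles level

For a squarefree $P$ prime to $N\ell$ and a quotient $\Delta$ of $(\mathbb Z/P\mathbb Z)^\times$, let $\Gamma_\Delta$ be the kernel of the map $\Gamma_1(N)\cap\Gamma_0(P)\to\Delta$ given by the lower right entry.

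**Proposition 5.1.** *Let $\kappa\ge2$ be an integer, $N>4$ a level, and $Q\nmid N\ell$ a prime. Let $\mathfrak m$ occur in $\mathcal M_\kappa(N)$ and be large over $L$. There are a squarefree $P$ prime to $N\ell Q$ and an $\ell$-group quotient $\Delta$ of $(\mathbb Z/P\mathbb Z)^\times$ such that:*

*(a) every $p\mid P$ splits completely in $L(\zeta_{N\ell})$ and satisfies $(\operatorname{tr}\bar\rho_{\mathfrak m}(\mathrm{Frob}_p))^2\ne4$;*

*(b) every $Z\in\mathcal M_\kappa(\Gamma_\Delta)_{\mathfrak m}$ with $T_QZ=0$ satisfies $\sum_{\delta\in\Delta}\langle\delta\rangle Z=0$.*

*Proof.* Write $\bar\rho=\bar\rho_{\mathfrak m}$. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, with uniformizer $\varpi$. Choose it so that its residue field $\mathbb F_1$ contains the entries and eigenvalues of all matrices in the image of $\bar\rho$. Let $\psi$ be the $(\kappa-1)$st power of the cyclotomic character times the Teichmüller lift of the nebentypus of $\mathfrak m$. Let $S$ be the set of primes dividing $N\ell Q$, and put
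$$V=\mathrm{ad}^0\bar\rho(1),\qquad r=1+\dim H^1(G_{\mathbb Q,S},V),\qquad j=4|S|-1.$$
For each $n\ge1$ we construct $P$ and $\Delta\cong(\mathbb Z/\ell^n\mathbb Z)^r$ satisfying (a). We then show that (b) holds when $n$ is large.

*Step 1: the primes.* Let $L_n=L(\zeta_{N\ell^n})$, and let $K_n$ be the extension of $L_n$ cut out by $\bar\rho$. The group $\mathrm{SL}_2(\mathbb F_0)$ is perfect, so $\mathrm{Gal}(K_n/L_n)$ contains it, as a normal subgroup of index prime to $\ell$. It acts absolutely irreducibly on $V$, and $H^1(\mathrm{SL}_2(\mathbb F_0),V)=0$ [DDT, Lemma 2.48]. By inflation and restriction, $H^1(\mathrm{Gal}(K_n/\mathbb Q),V)=0$.

Let $c$ be a cocycle representing a nonzero class in $H^1(G_{\mathbb Q,S},V)$. Then $c|_{G_{K_n}}$ is a nonzero equivariant homomorphism, so its image spans $V$. Choose $\sigma_0\in G_{L_n}$ such that $\bar\rho(\sigma_0)$ has distinct eigenvalues. The subspace $(\sigma_0-1)V$ is proper, and $c(\sigma_1\sigma_0)=c(\sigma_1)+c(\sigma_0)$ for $\sigma_1\in G_{K_n}$. So $c(\sigma_1\sigma_0)\notin(\sigma_0-1)V$ for some such $\sigma_1$.

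By Chebotarev's theorem, there are therefore $r$ primes $p\notin S$ that split completely in $L_n$, have distinct Frobenius eigenvalues, and make the map
$$H^1(G_{\mathbb Q,S},V)\to\bigoplus_pH^1(G_{\mathbb Q_p},V)\tag{5.1}$$
injective. Let $P$ be their product. Let $\Delta$ be the product of the quotients of order $\ell^n$ of the groups $(\mathbb Z/p\mathbb Z)^\times$. Since $\det\bar\rho(\mathrm{Frob}_p)=1$, condition (a) holds.

*Step 2: deformation rings.* Let $R$ be the universal ring for deformations of $\bar\rho$ that have determinant $\psi$ and are unramified outside $S$ and $P$. Adding framings at the primes of $S$ gives $R^\square\cong R[[y_1,\dots,y_j]]$. This is an algebra over the completed tensor product of the local lifting rings $R_v^\square$ with determinant $\psi$, for $v\in S$.

By [K2, Lemma 3.2.2], it is topologically generated over that product by $h+\sum_{v\in S}h^0(\mathbb Q_v,\mathrm{ad}\,\bar\rho)-1$ elements. Here $h$ is the dimension of the space of classes in $H^1(\mathbb Q,\mathrm{ad}^0\bar\rho)$ that are unramified outside $S$ and $P$ and trivial at $S$. The dual Selmer group is the kernel of (5.1), which is zero. In the Greenberg–Wiles formula [DDT, §2.3], each $p\mid P$ contributes $1$ and the real place contributes $-1$. Hence
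$$h=r-1-\sum_{v\in S}h^0(\mathbb Q_v,\mathrm{ad}^0\bar\rho),$$
and the number of generators is $r+|S|-2$, as in [K2, Proposition 3.2.5].

Define quotients $R_v$ of $R_v^\square$ as follows.

* For $v\mid N$, take the maximal reduced $\mathcal O$-flat quotient. Then $\dim R_v/\varpi\le3$ [Gee, §3].
* For $v=\ell$, take the reduced $\mathcal O$-flat quotient for crystalline lifts with Hodge–Tate weights $\{0,\kappa-1\}$. Then $\dim R_\ell/\varpi\le4$ ([K1, Theorem 3.3.8], with the determinant fixed).
* For $v=Q$, take the quotient for unramified lifts. Let $a_Q\in R_Q$ be the trace of Frobenius.

The ring $R_Q/\varpi$ is a completed local ring of the smooth irreducible threefold of matrices with a given nonzero determinant. The trace does not vanish identically on this threefold. So $\dim R_Q/(\varpi,a_Q)\le2$. Therefore the ring
$$R_\infty=\Big(\widehat{\bigotimes}_{v\in S}R_v\Big)[[x_1,\dots,x_{r+|S|-2}]]\Big/(\varpi,a_Q),$$
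which does not depend on $n$, satisfies
$$\dim R_\infty\le3(|S|-2)+4+2+(r+|S|-2)=r+j-1.\tag{5.2}$$

*Step 3: Hecke algebras.* Suppose $Z$ violates (b). Decompose $\mathcal M_\kappa(\Gamma_\Delta)_{\mathfrak m}$ under the operators $U_p$ with $p\mid P$. Replacing $Z$ by a component, we may assume that it lies in one generalized eigenspace $\mathcal H$, with eigenvalues $\alpha_p$. This space is the reduction of a direct summand of $S_\kappa(\Gamma_\Delta,\overline{\mathbb Z}_\ell)$.

Let $\mathbb T$ be the $\mathcal O$-algebra generated on that summand by the $T_v$ and $\langle v\rangle$ with $v\nmid NP\ell$. It is local, reduced, and finite flat over $\mathcal O$. Since $\bar\rho$ is absolutely irreducible, there is a lift $\rho:G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb T)$ with $\operatorname{tr}\rho(\mathrm{Frob}_v)=T_v$. As $\ell$ is odd, $\det\rho=\psi\xi^2$ for a character $\xi$ of $\ell$-power order and conductor dividing $NP$. The twist $\rho\otimes\xi^{-1}$ defines a map $R\to\mathbb T$. Let $\mathbb T'$ be its image.

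The character $\xi$ is unramified at $\ell$ and $Q$. So the twist is unramified at $Q$, and its specializations are crystalline at $\ell$ with weights $\{0,\kappa-1\}$. As $\mathbb T'[[y_1,\dots,y_j]]$ is reduced and flat, the map to it from each $R_v^\square$ factors through $R_v$. The element $a_Q$ maps to $\xi(Q)^{-1}T_Q$.

We claim that $\mathbb T'$ contains $\langle\delta\rangle$ for all $\delta\in\Delta$. Let $p\mid P$. The universal deformation restricted to $G_{\mathbb Q_p}$ is a sum of characters $\chi_1\oplus\chi_2$ [DDT, Lemma 2.44]. No eigenform with system $\mathfrak m$ is special at $p$, since $p\equiv1\pmod\ell$ and the Frobenius eigenvalues are distinct. So by [Ca], each eigenform in our summand has local representation a sum of two characters. The first is unramified, with Frobenius eigenvalue lifting $\alpha_p$. The second agrees on inertia with the nebentypus. Number the $\chi_i$ accordingly. Then the values of $\chi_2/\chi_1$ on inertia map onto the diamond operators at $p$, which proves the claim.

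*Step 4: counting.* Put $E=\mathbb T'/\mathrm{Ann}(Z)$. Both $\varpi$ and $a_Q$ vanish in $E$. Hence
$$E'=E[[y_1,\dots,y_j]]/(y_1^{\ell^n},\dots,y_j^{\ell^n})$$
is a quotient of $R_\infty$. Every nonzero ideal of $\mathbb F_1[\Delta]$ contains $\sum_\delta\delta$, and this element does not kill $Z$. So $\mathbb F_1[\Delta]\to E$ is injective, and
$$\dim_{\mathbb F_1}E'\ge\ell^{n(r+j)}.\tag{5.3}$$

Let $\mathfrak a$ be the augmentation ideal of $\mathbb F_1[\Delta]$, and let $\mathfrak n$ be the maximal ideal of $\mathbb T'$. The space $\mathcal H[\mathfrak a]$ lies in $\mathcal M_\kappa(\Gamma_1(N)\cap\Gamma_0(P))_{\mathfrak m}$. The eigenforms contributing to the latter are not special at any $p\mid P$, so they are old at every such $p$. Its dimension is therefore $c_0=2^r\dim\mathcal M_\kappa(N)_{\mathfrak m}$, which does not depend on $n$.

Thus $\mathfrak n^{c_0}$ kills $\mathcal H[\mathfrak a]$, and so it maps $\mathcal H[\mathfrak a^{i+1}]$ into $\mathcal H[\mathfrak a^i]$ for every $i$. Since $\mathfrak a^{r\ell^n}=0$, the ideal $\mathfrak n^{c_0r\ell^n}$ kills $\mathcal H$. It follows that the $(c_0r+j)\ell^n$-th power of the maximal ideal of $E'$ is zero. By (5.2), the Hilbert–Samuel function of $R_\infty$ gives
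$$\dim_{\mathbb F_1}E'=O\big(\ell^{n(r+j-1)}\big),$$
with a constant independent of $n$. For large $n$ this contradicts (5.3). ∎

## 6. Proof of Theorem A

**Theorem 6.1.** *Let $Q\nmid N\ell$ be prime. If $f\in\mathcal M_k(N)$ satisfies $(*)$, then $f$ is of theta type.*

*Proof.* Suppose not. Raise the weight so that $k\ge5/2$. Choose $D\geq1$ prime to $\ell$ with $\left(\frac{-D}Q\right)=\varepsilon$. Enlarge $N$, keeping it prime to $\ell Q$, so that $8D\mid N$. Take $L$ from Lemma 2.4. Take $s\ne Q$, $g=\sum f_i\vartheta_i$ and $\mathfrak m$ from Proposition 4.1. Replace $N$ by $Ns^2$, and take $P$ and $\Delta$ from Proposition 5.1.

Each $f_i$ satisfies $(*)$. Each $p\mid P$ is $1$ modulo $s$, so (2.3) and $S_pf=2f$ give
$$S_pf_i=2f_i.\tag{6.1}$$

For $y$ prime to $P$, let $[y]$ be its class in $\Delta$. For $\delta\in\Delta$ put
$$\vartheta_{i,\delta}=\sum_{(y,P)=1,\ [y]=\delta}\phi_i(y)q^{Dy^2},\qquad Y_\delta=\sum_i(f_i|V_{P^2})\,\vartheta_{i,\delta}.$$
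Let $\gamma\in\Gamma_1(N)\cap\Gamma_0(P^2)$ have upper left entry $a$. The transformation law of unary theta series [Sh, Proposition 2.1] gives $\vartheta_{i,\delta}|\gamma=\vartheta_{i,[a]\delta}$. By (2.1), $\gamma$ fixes $f_i|V_{P^2}$. Hence
$$Y_\delta|\gamma=Y_{[a]\delta}.\tag{6.2}$$
In particular $Y_1\in\mathcal M_\kappa(\Gamma_\Delta\cap\Gamma_0(P^2))$. Let $Z$ be the $\mathfrak m$-component of the trace of $Y_1$ to $\Gamma_\Delta$.

*The form $Z$ is killed by $T_Q$.* An exponent of $Y_1$ has the shape $n=P^2m+Dy^2$, where $m$ is an exponent of some $f_i$. Suppose $Q\,\|\,n$. If $Q\nmid y$, then $\left(\frac mQ\right)=\left(\frac{-D}Q\right)=\varepsilon$. If $Q\mid y$, then $Q\,\|\,m$. Both cases are excluded by $(*)$. So $T_QY_1$ is a series in $q^Q$, and it is constant by Lemma 2.2. Its $\mathfrak m$-component is zero, and therefore $T_QZ=0$.

By Proposition 5.1(b), the trace of $Z$ to $\Gamma_1(N)\cap\Gamma_0(P)$ is zero. Hence so is its trace to $\Gamma_1(N)$.

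*The trace of $Z$ to $\Gamma_1(N)$ is nonzero.* By (6.2), this trace is the $\mathfrak m$-component of the trace of $\sum_\delta Y_\delta$ from $\Gamma_1(N)\cap\Gamma_0(P^2)$. Every divisor of $P$ is $1$ modulo $s$. So inclusion–exclusion on the condition $(y,P)=1$ gives
$$\sum_\delta Y_\delta=\sum_{ee'=P}(-1)^{\omega(e)}\sum_i\big((f_i|V_{e'^2})\,\vartheta_i\big)\big|V_{e^2},$$
where $\omega$ counts prime factors.

A trace at one prime commutes with $V_{p^2}$ for any other prime $p \mid P$, by (2.1). In the term indexed by $e$, first take the trace at the primes dividing $e'$. Since $\vartheta_i$ is invariant under $\Gamma_1(N)$, equation (6.1) turns the inner sum into $2^{\omega(e')}g|V_{e^2}$. The trace at the primes dividing $e$ then gives $2^{\omega(e')}\big(\prod_{p\mid e}S_p\big)g$. Summing over $e$ and using (2.3), we find
$$\mathrm{Tr}\,Z=\prod_{p\mid P}(2-S_p)\,g_{\mathfrak m}=\prod_{p\mid P}(4-T_p^2)\,g_{\mathfrak m}.$$
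By Proposition 5.1(a), each $4-T_p^2$ is invertible on $\mathcal M_\kappa(N)_{\mathfrak m}$. Since $g_{\mathfrak m}\ne0$, the trace is nonzero. This is a contradiction. ∎

*Proof of Theorem A.* We prove the theorem for every $f\in\mathcal M_k(N)$ not of theta type. By Lemma 2.1 and induction on the number of primes dividing $A$, it suffices to show that $f_{[B,Q^2]}$ is not of theta type when $Q\nmid N\ell$ is prime.

Suppose it is. Lemma 2.3(b) with $M=NQ^4$ gives a form $f'=f_{[n_1,s]}$, not of theta type and of level prime to $Q$, with $f'_{[B,Q^2]}=0$. Proposition 3.1 then gives a form that satisfies $(*)$ and is not of theta type. This contradicts Theorem 6.1. ∎

## 7. Applications

For $\ell\ge5$, let $\Theta=q\,d/dq$. The Serre derivative, together with $E_{\ell-1}\equiv1$ and $E_{\ell+1}\equiv E_2$, shows that $\Theta$ maps $\mathcal M_k(N)$ to $\mathcal M_{k+\ell+1}(N)$. For $\varepsilon\in\{0,\pm1\}$, let $h^{(\varepsilon)}$ be the part of $h$ supported on the $n$ with $\left(\frac n\ell\right)=\varepsilon$. As in [DR],
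$$h^{(\pm1)}=\tfrac12\big(\Theta^{\ell-1}\pm\Theta^{(\ell-1)/2}\big)h,\qquad h^{(0)}=h-\Theta^{\ell-1}h.$$
So $h\in\mathcal M_k(N)$ implies $h^{(\varepsilon)}\in\mathcal M_{k+\ell^2-1}(N)$.

### Partitions

The following lemma is a theta cycle argument in the style of [KO, AB, DR].

**Lemma 7.1.** *Let $\ell\ge13$, and let $h\in\mathcal M_{(\ell-2)/2}(N)$ be nonzero with zero constant term. Then $h^{(\varepsilon)}\ne0$ for each $\varepsilon\in\{0,\pm1\}$.*

*Proof.* We may assume $N>4$. Write $\mathrm{fil}$ for the filtration in integral weight. Recall that $\mathrm{fil}(\Theta X)\le\mathrm{fil}(X)+\ell+1$, with equality if and only if $\ell\nmid\mathrm{fil}(X)$ [Gr, §4].

The form $X=h\theta^\ell$ is non-constant of weight $\ell-1$, and $X^{(\varepsilon)}=h^{(\varepsilon)}\theta^\ell$. So $\mathrm{fil}(X)=\ell-1$ and $\mathrm{fil}(\Theta X)=2\ell$. Hence $w_2:=\mathrm{fil}(\Theta^2X)$ is one of $4$, $\ell+3$, $2\ell+2$. It follows that
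$$\mathrm{fil}(\Theta^{2+i}X)=w_2+i(\ell+1)$$
for $0\le i\le\ell-4$, and also for $i=\ell-3$ unless $w_2=4$.

If $X^{(\pm1)}=0$, then $\Theta^{(\ell+1)/2}X=\mp\Theta X$. This is impossible, since the left side has filtration greater than $2\ell$.

If $X^{(0)}=0$, then $\Theta^{\ell-1}X=X$, which forces $w_2=4$. So $(\Theta^2X)^2=(\theta^2)^\ell(\Theta^2h)^2$ is the $q$-expansion of a nonzero form of weight $8$. The weight one form $\theta^2$ vanishes only at cusps, where the Hasse invariant does not vanish. So the weight $8$ form is divisible by $(\theta^2)^\ell$. The quotient is a nonzero holomorphic form of weight $8-\ell<0$, which is impossible. ∎

*Proof of Theorem B.* Let $a(m)$ be the reduction of $p\left(\frac{m+1}{24}\right)$, taken to be zero unless $m\equiv-1\pmod{24}$. Put $m_0=24B-1$. The hypothesis says that $a(m)=0$ for $m\equiv m_0\pmod{24A}$.

By Radu's theorems [R1, R2], we have $\ell\ge5$, $\ell\mid A$ and $\left(\frac{-m_0}\ell\right)\in\{0,-1\}$. The vanishing persists when $m_0$ is replaced by $u^2m_0$ with $(u,6A)=1$ [R1]. This is the computation of Lemma 2.1 for $1/\eta(24\tau)$ and $\gamma\in\Gamma_0(576(24A)^2)$, combined with the $q$-expansion principle in the form given in [ABR, §2].

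Replacing $A$ by $\ell A$ if necessary, write $A=2^\alpha3^\beta\ell^2A'$ with $A'$ cube-free and prime to $6\ell$. The integers $\equiv-1\pmod{24}$ lie in a single square class of $\mathbb Z_2^\times\times\mathbb Z_3^\times$. Hence
$$a(m)=0\quad\text{if } m\equiv m_0 \pmod{A'}\ \text{ and }\ m\equiv u^2m_0 \pmod{\ell^2}\ \text{ for some } u \text{ prime to }\ell.\tag{7.1}$$

By [ABR, §§1–2],
$$F_-=\sum_{\left(\frac{-m}\ell\right)=-1}a(m)q^m\in\mathcal M_{(\ell^2-2)/2}(576),\qquad F_0=\sum_na(\ell n)q^n\in\mathcal M_{(\ell-2)/2}(576).$$
We have $F_-\ne0$ by [KO], and $F_0\ne0$ for $\ell\ge13$ by [AB].

Suppose $\left(\frac{-m_0}\ell\right)=-1$. The exponents of $F_-$ are non-squares prime to $6\ell$. So $F_-$ is not of theta type, by Lemma 2.3(a). By (7.1) it vanishes on the progression $m_0\bmod A'$. This contradicts Theorem A.

Thus $m_0=\ell n_0$ for an integer $n_0$. Suppose $\ell\ge13$, and put $\varepsilon=\left(\frac{n_0}\ell\right)$. By (7.1), $F_0^{(\varepsilon)}$ vanishes on the progression $n_0\bmod A'$. By Theorem A it is of theta type.

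On the other hand, Lemma 7.1 shows that $F_0$ has an exponent that is a non-residue modulo $\ell$. This exponent is a non-square prime to $6\ell$, so $F_0$ is not of theta type. Lemma 2.3(b) now gives a nonzero $h=(F_0)_{[n_1,s]}$ with $h^{(\varepsilon)}=0$. This contradicts Lemma 7.1. Hence $\ell\in\{5,7,11\}$ and $\ell\mid 24B-1$. ∎

### Class numbers

Theorem A does not apply at the primes $2$ and $\ell$. We handle them with one explicit field.

**Lemma 7.2.** *Let $\ell\ge5$. For any prescribed splitting behaviour at $2$ and $\ell$, there is an imaginary quadratic field with this behaviour whose class number is prime to $\ell$ and whose discriminant has a prime factor $v\nmid2\ell$.*

*Proof.* We use $\mathbb Q(\sqrt{-n})$ with $n$ squarefree and $n\equiv7$, $3$ or $5\pmod8$, according as $2$ is to be split, inert or ramified. If $\ell$ is to be unramified, choose $0<n<8\ell$ with the required value of $\left(\frac{-n}\ell\right)$ and pass to its squarefree part. If $\ell$ is to be ramified, choose $n=\ell m$ with $m\in\{3,5,7,17\}$. Here $m\ne\ell$, since $n\not\equiv1\pmod8$. In both cases $n$ has a prime factor $v\nmid 2\ell$.

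Ramaré [Ram] proved that $|L(1,\chi)|\le\frac12\log d+0.71$ for primitive $\chi$ of conductor $d>1$. By the class number formula and genus theory, for $n>3$ the odd part of the class number is at most
$$\frac{\sqrt n}\pi\Big(\tfrac12\log4n+0.71\Big),$$
and at most half of this if $n$ is composite. In both cases this is at most $\sqrt\ell\,(0.451\log\ell+2.2)$, which is less than $\ell$ for $\ell\ge11$.

For $\ell=5$ and for $\ell=7$, the following fields cover all nine cases.

| $n$ | 7 | 15 | 31 | 119 | 3 | 11 | 35 | 13 | 21 | 85 |
|---|---|---|---|---|---|---|---|---|---|---|
| class number | 1 | 2 | 3 | 10 | 1 | 1 | 2 | 2 | 4 | 4 |

This completes the proof. ∎

*Proof of Theorem C.* We may assume that behaviour is prescribed at both $2$ and $\ell$. Let $-n_0$ be the discriminant of a field given by Lemma 7.2. Let $u$ be a prime outside $S_+\cup S_-\cup S_0$ that is inert in this field. Let $\mathcal X$ be the set of $n>0$ with $\left(\frac{-n}u\right)=-1$ and
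$$-n\equiv1\pmod 8,\qquad -n\equiv5\pmod 8,\qquad\text{or}\qquad -n\equiv8,12\pmod{16},$$
according as $2$ is to be split, inert or ramified.

Let $H(n)$ be the Hurwitz class number. By Zagier [Za], $\sum H(n)q^n$ is the holomorphic part of a form of weight $3/2$ on $\Gamma_0(4)$ whose non-holomorphic part involves only the powers $q^{-y^2}$. The condition at $u$ excludes these powers. So
$$f_0=\sum_{n\in\mathcal X}H(n)q^n\in\mathcal M_{3/2}(N),\qquad N=2^{10}u^2.$$

If $\ell$ is to be unramified, let $f$ be the appropriate one of $f_0^{(\pm1)}$. If $\ell$ is to be ramified, let $f$ be the part of $f_0$ supported on the $n$ with $\ell\,\|\,n$. The relation $H(\ell^2n)\equiv\big(1-\left(\frac{-n}\ell\right)\big)H(n)\pmod\ell$ gives
$$f=f_0^{(0)}-\Big(f_0-\left(\tfrac{-1}\ell\right)\Theta^{(\ell-1)/2}f_0\Big)^{\ell^2}.$$
All weights here are congruent to $3/2$ modulo $\ell-1$. So in every case $f\in\mathcal M_k(N)$ for some half-integral $k$.

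The integer $n_0$ is an exponent of $f$, and it has odd order at $v\nmid N\ell$. Thus $f$ is not of theta type. The remaining splitting conditions hold on a suitable progression with cube-free modulus prime to $N\ell$. By Theorem A, there are infinitely many fields $K=\mathbb Q(\sqrt{-n})$ with all the prescribed behaviour and with $\ell\nmid H(n)$. Since $H(n)$ is an integer multiple of $2h_K/|\mathcal O_K^\times|$, we conclude that $\ell\nmid h_K$. ∎

### Siegel modular forms

*Proof of Corollary D.* Write $T_0=\left(\begin{smallmatrix}2n_0&r\\r&2m\end{smallmatrix}\right)$, where $\gcd(n_0,r,m)=1$. After an $\mathrm{SL}_2(\mathbb Z)$ change of variables we may assume that $m$ is prime to $Av\ell$. Let $\kappa$ be the weight of $F$. The theta decomposition of the $m$th Fourier–Jacobi coefficient [EZ, §5] shows that
$$h=\sum_n a\left(\begin{smallmatrix}2n&r\\r&2m\end{smallmatrix}\right)q^{4nm-r^2}\in\mathcal M_{\kappa-1/2}(16m^2).$$
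Put $\varepsilon=\left(\frac{\det T_0}\ell\right)$. Then $\det T_0$ is an exponent of $h^{(\varepsilon)}$, so $h^{(\varepsilon)}$ is not of theta type, by Lemma 2.3(a). Now apply Theorem A to $h^{(\varepsilon)}$. ∎
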